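# Barycentric simplices and the dimension of spaces with curvature bounded above

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use simplices defined by Karcher means to compute the covering dimension of metric spaces that need not be separable. A centre of mass construction fills in each finite set of points with a barycentric simplex, which we call non-degenerate when it has positive volume. Under two Lipschitz conditions on the centre of mass, we show that the covering dimension of the space is the largest dimension of a non-degenerate simplex. The conditions hold in complete CAT(0) spaces, in small balls of CAT(κ) spaces, and in complete spaces with a conical geodesic bicombing. It follows that the covering dimension of any space with curvature bounded above equals its geometric dimension. This was conjectured by Kleiner, and was known for separable spaces. The main step is to show that the top relative homology groups of the space are free abelian, which we do by equipping them with a discrete norm.

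## 1 Introduction

This work concerns metric spaces with *curvature bounded above*. By this we mean that each point is the centre of a closed ball that is a complete CAT(κ) space for some $\kappa\in\mathbb R$. Such a space $X$ has two natural dimensions. The *covering dimension* $\dim X$ is the least $n$ such that every finite open cover has an open refinement in which no point belongs to more than $n+1$ sets. The *geometric dimension* is infinitesimal. It is the smallest function on these spaces that vanishes on discrete spaces and exceeds by at least one its value on each space of directions.

Kleiner [Kle99] conjectured that the two dimensions always agree. The difficulty lies with spaces that are not separable. These arise in ordinary practice, since asymptotic cones and Tits boundaries of cocompact CAT(0) spaces are usually of this kind.

Our approach is through centres of mass. Let $x_0,\dots,x_k$ be points of a complete CAT(0) space, and let $\lambda$ belong to the standard simplex $\Delta^k$. The function
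$$
y\mapsto \sum_{i=0}^k\lambda_i\,d(y,x_i)^2 \tag{1}
$$
has a unique minimiser, called the *Karcher mean*. As $\lambda$ varies, the minimiser sweeps out a *barycentric simplex*. We call this simplex *degenerate* if its $k$-dimensional Hausdorff measure is zero. We will show that if all simplices of dimension greater than $n$ are degenerate, then the covering dimension of the whole space is at most $n$. Kleiner's conjecture is a consequence.

### 1.1 Previous work

The Riemannian centre of mass was developed by Karcher [Kar77]. Dyer, Vegter and Wintraecken [DVW14] found criteria for the resulting simplices to be non-degenerate, and assembled such simplices into triangulations of manifolds. Like them, we deduce global topology from the behaviour of individual barycentric coordinate maps. We do so in the opposite regime, where the simplices are known to be degenerate and no triangulation is available.

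In singular spaces, barycentric simplices were introduced earlier by Kleiner [Kle99]. He used them to prove that the geometric dimension is the supremum of the covering dimensions of the *compact* subsets, and that relative homology of open sets vanishes above that dimension. The equality with $\dim X$ is known for separable spaces. The general conjecture is recorded by Alexander, Kapovitch and Petrunin [AKP24], and it is related to questions of Gromov [Gro93, §6]. Some non-separable spaces, such as $\mathbb R$-trees and Euclidean buildings, are covered by the Nagata dimension bounds of Lang and Schlichenmaier [LS05]. To the best of our knowledge the general case has remained open.

Several of our ingredients are established techniques. The supports of top-dimensional homology classes, and their volume growth, were studied by Bestvina, Kleiner and Sageev [BKS16]. Wenger [Wen11] and Kleiner and Lang [KL20] use metric currents for related purposes. The homology of currents is compared with singular homology in [RS09, Mit19], and we prove the case that we need directly. Straightening by barycentres is standard in bounded cohomology; see for example [LW19, BF26]. Finally, we rely on the theorem of Steprāns [Ste85] that an abelian group with a discrete norm is free. Our contribution is to put such a norm on top-dimensional homology, and to apply it to covering dimension.

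### 1.2 Overview

In a general metric space, compact subsets say little about covering dimension. For example, there are totally disconnected metric spaces of every finite dimension, and all their compact subsets have dimension zero.

For our spaces the gap can be located precisely. The inequality $\dim X\le n$ means that maps from closed subsets of $X$ to $S^n$ extend over $X$. The obstructions lie in the cohomology of pairs $(X,V)$ with $V$ open. Compact subsets control the *homology* of these pairs, which vanishes above degree $n$. This leaves one obstruction group,
$$
H^{n+1}(X,V;\mathbb Z)\cong\operatorname{Ext}(H_n(X,V),\mathbb Z).
$$
An uncountable abelian group can have non-zero Ext even when all its countable subgroups are free. So this group cannot be dealt with by passing to separable subspaces.

We show that $H_n(X,V)$ is free. Since $(n+1)$-simplices have no volume, an $n$-dimensional class determines a measure near $X\setminus V$, independently of the cycle representing it. Moving the cycle towards a point, by varying the weights in a centre of mass, shows that the density of this measure is bounded. The same argument shows that the density is at least a fixed positive constant on the support. The supremum of the density is therefore a discrete norm.

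### 1.3 Outline and main results

In Section 2 we state the two properties that we require of a centre of mass (Definition 1), give examples, and introduce the barycentric coordinate map. In Section 3 we show that homology classes are detected by the currents that they define. Section 4 contains the construction of the norm and the proof of our main result.

**Theorem 1 (Dimension criterion).** Let $X$ be a non-empty complete metric space with a centre of mass. Then the following three quantities, finite or infinite, are equal:

1. the covering dimension of $X$;
2. the supremum of the covering dimensions of the compact subsets of $X$;
3. the supremum of the dimensions of the non-degenerate barycentric simplices in $X$.

The theorem applies to all complete spaces with a conical geodesic bicombing. These include Busemann convex spaces and injective metric spaces, so no curvature bound is needed. In Section 5 we apply it locally and settle Kleiner's conjecture.

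**Theorem 2 (Curvature bounded above).** The covering dimension of a space with curvature bounded above equals its geometric dimension. So do its small and large inductive dimensions.

This determines the dimension of the spaces at infinity mentioned above.

**Theorem 3 (Rank).** Let $X$ be a proper CAT(0) space whose isometry group acts cocompactly, and let $r$ be the largest dimension of an isometrically embedded Euclidean space in $X$. Then every asymptotic cone of $X$ has covering dimension $r$, and the Tits boundary of $X$ has covering dimension $r-1$.

## 2 Barycentric simplices

In this section we set up the centre of mass construction and show that its simplices can be used to represent homology classes. We write $B(x,r)$ and $\overline B(x,r)$ for open and closed balls, $\delta_x$ for the unit mass at $x$, and $\mathcal H^k$ for Hausdorff measure. Homology is singular, with integer coefficients.

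### 2.1 Centre of mass

**Definition 1 (Centre of mass).** A *centre of mass* with constant $L\ge1$ on a metric space $X$ is a map $\beta$ from the finitely supported probability measures on $X$ to $X$, such that $\beta(\delta_x)=x$ and the following two conditions hold. For all weights $\lambda\in\Delta^k$ and all points $x_i,y_i$, not necessarily distinct,
$$
d\Big(\beta\big(\textstyle\sum_i\lambda_i\delta_{x_i}\big),\,\beta\big(\textstyle\sum_i\lambda_i\delta_{y_i}\big)\Big)\le L\sum_i\lambda_i\,d(x_i,y_i). \tag{C1}
$$
For all $x,y\in X$ and $t\in[0,1]$,
$$
d\big(x,\beta((1-t)\delta_x+t\delta_y)\big)\ge \frac{t}{L}\,d(x,y). \tag{C2}
$$

Condition (C1) is the Wasserstein Lipschitz condition used by Mendel and Naor [MN13]. When $L=1$ it implies (C2). Indeed, the point $\beta((1-t)\delta_x+t\delta_y)$ is then within $(1-t)d(x,y)$ of $y$.

In a complete CAT(0) space the Karcher mean defined by (1) satisfies (C1) with $L=1$ [Stu03, Theorem 6.3].

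More generally, a *conical geodesic bicombing* is a choice of constant speed geodesics $\sigma_{xy}:[0,1]\to X$ from $x$ to $y$ such that
$$
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y').
$$
Every complete metric space with such a bicombing has a map $\beta$ with $\beta(\delta_x)=x$ that satisfies (C1) with $L=1$. See Basso [Bas18, Bas24], whose work builds on constructions of Es-Sahib and Heinich, Navas, and Descombes.

For positive curvature bounds we use a cone.

**Lemma 2 (Small balls).** A closed ball $B$ of radius at most $1/2$ in a complete CAT(1) space has a centre of mass with constant $\pi$.

*Proof.* The ball is convex, so it is a complete CAT(1) space. Its Euclidean cone $C$ is therefore a complete CAT(0) space [BH99, I.5.9, II.3.14]. Write points of $C$ as $(a,y)$, where $a\ge 0$ is the radial coordinate. Then
$$
d_C\big((a,y),(a',y')\big)^2=(a-a')^2+4aa'\sin^2\big(d(y,y')/2\big).
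$$
The map $y\mapsto(1,y)$ is $1$-Lipschitz. Given a measure on $B$, push it forward by this map and let $(a,y)$ be its Karcher mean in $C$. We define $\beta$ of the measure to be $y$.

Let $p$ be the centre of $B$. By (C1) in $C$, the point $(a,y)$ is within $1/2$ of $(1,p)$, so $a\ge1/2$. On the set $\{a\ge 1/2\}$ the formula above gives $d_C\ge\sin(d/2)\ge d/\pi$. This proves (C1) with $L=\pi$.

For (C2), put $\theta=d(x,y)\le1$. The cone over the geodesic from $x$ to $y$ is a flat convex sector of angle $\theta$. The mean of $(1-t)\delta_x+t\delta_y$ is the point with parameter $t$ on the chord of this sector. It has radial coordinate at most $1$, and it lies at distance $t\sin\theta$ from the line containing the ray through $x$. Its angle from that ray is thus at least $t\sin\theta\ge t\theta/\pi$. ∎

From here until the end of Section 4, $X$ is a non-empty complete metric space with a centre of mass $\beta$ of constant $L$.

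### 2.2 The barycentric coordinate map

The *barycentric coordinate map* with vertices $x_0,\dots,x_k\in X$ is
$$
\mathcal B:\Delta^k\to X,\qquad \mathcal B(\lambda)=\beta\Big(\sum_i\lambda_i\delta_{x_i}\Big).
$$
Its restriction to a face is the barycentric coordinate map of the vertices of that face. Hence any map from the vertices of a simplicial complex to $X$ extends over the complex, and we denote this extension by $\mathcal B$ too.

Taking all $y_i$ equal to $y$ in (C1) gives
$$
d(\mathcal B(\lambda),y)\le L\max_i d(x_i,y). \tag{2}
$$
Two weight vectors $\lambda,\lambda'$ share the mass $\min(\lambda_i,\lambda_i')$ at each $x_i$. Matching the remaining mass arbitrarily and applying (C1), we get
$$
d(\mathcal B(\lambda),\mathcal B(\lambda'))\le L\max_{i,j}d(x_i,x_j)\sum_i|\lambda_i-\lambda_i'|. \tag{3}
$$
By (C1) and (3), a centre of mass is jointly Lipschitz in the weights and the points, as long as the points stay in a bounded set.

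**Definition 3 (Barycentric simplex).** The image $\mathcal B(\Delta^k)$ is a *barycentric $k$-simplex*. It is *non-degenerate* if $\mathcal H^k(\mathcal B(\Delta^k))>0$. We write $\operatorname{bdim}X$ for the supremum of those $k$ for which a non-degenerate barycentric $k$-simplex exists.

This is weaker than non-degeneracy in [DVW14], where $\mathcal B$ is required to be a smooth embedding. It is enough for a lower bound on dimension.

**Lemma 4.** A non-degenerate barycentric $k$-simplex has covering dimension at least $k$.

*Proof.* We may assume $k\ge1$. By Kirchheim's theorem [Kir94], for almost every $a\in\Delta^k$ there is a seminorm $N_a$ such that
$$
d(\mathcal B(u),\mathcal B(v))=N_a(u-v)+o(|u-a|+|v-a|).
$$
By the area formula in the same paper, the image is $\mathcal H^k$-null unless $N_a$ is a norm on a set of positive measure. Choose an interior point $a$ where $N_a$ is a norm. If $Q$ is a sufficiently small cube centred at $a$, then opposite faces of $Q$ have disjoint images.

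Suppose $\dim\mathcal B(Q)<k$. Then these $k$ pairs of images can be separated in $\mathcal B(Q)$ by $k$ closed sets with empty intersection. The preimages of these sets separate the pairs of opposite faces of $Q$ and have empty intersection, which is impossible [Eng95, §§1.7–1.8]. ∎

### 2.3 Straightening

For a singular chain $c$, let $|c|$ be the union of the images of the simplices that occur in $c$. The chain is *Lipschitz* if all these simplices are Lipschitz maps, and *barycentric* if they are all barycentric coordinate maps.

**Lemma 5 (Straightening).** Let $V\subset X$ be open.

1. Every class in $H_k(X,V)$ is represented by a barycentric chain.
2. If a Lipschitz relative cycle $c$ represents zero in $H_k(X,V)$, then $c=\partial a+e$, where $a$ and $e$ are Lipschitz chains and $|e|\subset V$.

*Proof.* For a singular simplex $s$ with vertices $x_i$, let $\operatorname{St}(s)$ be the barycentric coordinate map with the same vertices. The homotopy
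$$
(\lambda,t)\mapsto\beta\Big((1-t)\delta_{s(\lambda)}+t\sum_i\lambda_i\delta_{x_i}\Big)
$$
joins $s$ to $\operatorname{St}(s)$ and is compatible with faces. It is Lipschitz if $s$ is. By (2), it moves points by at most $L$ times the diameter of the image of $s$.

Let $R_j$ be $j$-fold barycentric subdivision followed by $\operatorname{St}$. Combining the prisms of these homotopies with the usual chain homotopy for subdivision, we obtain operators $Q_j$ with
$$
\mathrm{id}-R_j=\partial Q_j+Q_j\partial .
$$
They take Lipschitz chains to Lipschitz chains. For any fixed chain $c$, the sets $|R_jc|$ and $|Q_jc|$ lie in any given neighbourhood of $|c|$ once $j$ is large.

If $|\partial c|\subset V$, it follows that $R_jc$ is a relative cycle homologous to $c$ for large $j$. This proves the first assertion. For the second, write $c=\partial a'+e'$ with singular chains $a',e'$ and $|e'|\subset V$. Then
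$$
c=\partial(R_ja'+Q_jc)+(R_je'+Q_j\partial c),
$$
and for large $j$ this has the required form. ∎

## 3 Degeneracy and homology

We now associate a measure to each Lipschitz chain. We show that the measure is zero in any degree in which the barycentric simplices are degenerate, and that it detects relative homology.

### 3.1 The current of a Lipschitz chain

We use the metric currents of Ambrosio and Kirchheim [AK00]. A Lipschitz simplex $s:\Delta^k\to X$ defines the current
$$
T_s(\phi,\pi)=\int_{\Delta^k}(\phi\circ s)\,\det D(\pi\circ s),
$$
where $\phi:X\to\mathbb R$ is bounded and Lipschitz, and $\pi:X\to\mathbb R^k$ is Lipschitz. Extending linearly, each Lipschitz $k$-chain $c$ defines an integer rectifiable current $T_c$ with compact support.

We write $\mu_c$ for the mass measure of $T_c$. It is a finite Borel measure, it depends only on $T_c$, and its support lies in $|c|$. Its upper density is
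$$
\Theta(c,x)=\limsup_{r\to0}\ r^{-k}\mu_c(B(x,r)).
$$
We need the following standard facts, for $k\ge1$.

* **(T1)** $T_{\partial c}=\partial T_c$.
* **(T2)** $\mu_{c+c'}\le\mu_c+\mu_{c'}$, and $\mu_{mc}=|m|\mu_c$ for $m\in\mathbb Z$. Also, $T_c(\phi,\pi)=0$ whenever $\phi$ vanishes on $\operatorname{spt}\mu_c$.
* **(T3)** If $F:X\to X$ is Lipschitz, then $\mu_{F_\#c}(E)\le\operatorname{Lip}(F)^k\mu_c(F^{-1}E)$ for every Borel set $E$.
* **(T4)** There is a constant $\gamma_k>0$, depending only on $k$, such that $\Theta(c,x)\ge\gamma_k$ for $\mu_c$-almost every $x$.

The first three are in [AK00, §§2–3]. For the last, $\mu_c$ is the restriction of $\mathcal H^k$ to a rectifiable set, multiplied by a positive integer multiplicity and by an area factor that is at least $k^{-k/2}$ [AK00, §9]. Rectifiable sets of finite measure have density one almost everywhere [Kir94], and (T4) follows.

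### 3.2 Degenerate simplices

**Lemma 6 (Vanishing of currents).** If $k>\operatorname{bdim}X$, then $T_c=0$ for every Lipschitz $k$-chain $c$.

*Proof.* It suffices to treat a single Lipschitz simplex $s$. Freudenthal's subdivision [Fre42] cuts $\Delta^k$ into $j^k$ simplices whose thickness is bounded below independently of $j$. Thus, for a constant $C$ depending only on $k$, each piece has diameter at most $C/j$, and its barycentric coordinates are $Cj$-Lipschitz.

Let $s_j$ agree with $s$ at the vertices of this subdivision, and be the barycentric coordinate map on each piece. By (3), the Lipschitz constants of the $s_j$ are uniformly bounded. By (2), the $s_j$ converge uniformly to $s$.

The image of $s_j$ is a finite union of degenerate $k$-simplices. So $\pi\circ s_j$ has null image for every Lipschitz $\pi:X\to\mathbb R^k$, and the area formula shows that $\det D(\pi\circ s_j)=0$ almost everywhere. Jacobians are weak\* continuous under uniform convergence with bounded Lipschitz constants [AK00, Example 3.2]. Hence $\det D(\pi\circ s)=0$ almost everywhere, and $T_s=0$. ∎

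### 3.3 Detecting homology classes

**Proposition 7.** Let $V\subset X$ be open, let $k\ge1$, and let $c$ be a Lipschitz $k$-chain with $|\partial c|\subset V$. If $\operatorname{spt}\mu_c\subset V$, then $c$ represents zero in $H_k(X,V)$.

*Proof.* Put $K=|c|$ and $Z=|\partial c|\cup\operatorname{spt}\mu_c$. These are compact sets, and $Z\subset K\cap V$. Choose $\epsilon>0$ so that every point within distance $L\epsilon$ of $Z$ lies in $V$.

Since $\mathcal H^{k+1}(K)=0$, Szpilrajn's theorem gives $\dim K\le k$ [HW41, Chapter VII]. So $K$ has a finite cover by non-empty relatively open sets $U_i$ of diameter at most $\epsilon$, with no point in more than $k+1$ of them. Choose points $p_i\in U_i$ and a Lipschitz partition of unity $\{\phi_i\}$ on $K$ with $\{\phi_i>0\}\subset U_i$.

Put $I(x)=\{i:\phi_i(x)>0\}$. Let $P$ be the simplicial complex formed by the subsets of the sets $I(x)$ with $x\in K$, and let $P_0$ be the subcomplex obtained by using only $x\in Z$. Then $\dim P\le k$. The partition of unity defines a Lipschitz map
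$$
\Phi:(K,Z)\to(P,P_0).
$$
The points $p_i$ define a barycentric coordinate map $\mathcal B:P\to X$, and $\mathcal B(P_0)\subset V$ by (2). The homotopy
$$
(x,t)\mapsto\beta\Big((1-t)\delta_x+t\sum_i\phi_i(x)\delta_{p_i}\Big)
$$
moves points by at most $L\epsilon$. It therefore joins the inclusion $(K,Z)\to(X,V)$ to $\mathcal B\circ\Phi$ through maps of pairs. It remains to show that $\Phi_*[c]=0$ in $H_k(P,P_0)$.

Because $\dim P\le k$, this class is a relative simplicial cycle. Its coefficient on a $k$-simplex $\tau=\{i_0,\dots,i_k\}$ not in $P_0$ is the degree of $\Phi_\#c$ over the interior of $\tau$. Choose a smooth function $\psi$, compactly supported in that interior, with
$$
\int_\tau\psi\,d\lambda_{i_1}\wedge\dots\wedge d\lambda_{i_k}=1,
$$
and extend it by zero to $P$. The degree is the integral of this form over $\Phi_\#c$, which equals
$$
T_c\big(\psi\circ\Phi,\,(\phi_{i_1},\dots,\phi_{i_k})\big).
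$$
Here the functions have been extended from $K$ to bounded Lipschitz functions on $X$. Since $\Phi(Z)\subset P_0$, the function $\psi\circ\Phi$ vanishes on $\operatorname{spt}\mu_c$. By (T2), the coefficient is zero. ∎

Together with Lemmas 5 and 6, this gives
$$
H_k(X,V)=0\qquad\text{for every open }V\subset X\text{ and every }k>\operatorname{bdim}X. \tag{4}
$$

## 4 Dimension criteria

Throughout this section we assume that $n=\operatorname{bdim}X$ satisfies $1\le n<\infty$; the other cases are dealt with at the end. We first control the density of $n$-dimensional cycles. We then deduce that $H_n(X,V)$ is free, and use this to extend maps into $S^n$.

### 4.1 The density of a top-dimensional cycle

The next lemma is a form of the monotonicity formula for area minimising cycles. Here no minimising hypothesis is needed, because every deformation of an $n$-chain sweeps out a zero current.

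**Lemma 8 (Dilation).** Let $c$ be a Lipschitz $n$-chain, and suppose that $B(x,r)$ is disjoint from $|\partial c|$. Then
$$
\frac{\mu_c(B(x,\rho))}{\rho^n}\le L^{2n}\,\frac{\mu_c(B(x,r))}{r^n}\qquad\text{for }0<\rho\le r/L .
$$
In particular, $\Theta(c,x)\le L^{2n}r^{-n}\mu_c(B(x,r))$.

*Proof.* For $u\in[0,1]$ define
$$
D_u(y)=\beta\big((1-u)\delta_x+u\delta_y\big).
$$
Then $D_1$ is the identity, and $\operatorname{Lip}(D_u)\le Lu$ by (C1). Put $t=L\rho/r$. By (C2),
$$
d(x,D_u(y))\ge\rho\qquad\text{whenever }u\in[t,1]\text{ and }d(x,y)\ge r. \tag{5}
$$

The homotopy $D_u$, $u\in[t,1]$, is Lipschitz on bounded sets. Its prism operator gives
$$
c-(D_t)_\#c=\partial a+e,
$$
where $a$ is a Lipschitz $(n+1)$-chain and $e$ is the Lipschitz $n$-chain swept out by $\partial c$. Lemma 6 and (T1) show that $T_{\partial a}=0$. By (5), $|e|$ is disjoint from $B(x,\rho)$, and also $D_t^{-1}B(x,\rho)\subset B(x,r)$. Using (T2) and (T3), we find
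$$
\mu_c(B(x,\rho))\le\mu_{(D_t)_\#c}(B(x,\rho))\le(Lt)^n\mu_c(B(x,r)).
$$
Substituting the value of $t$ gives the claim. ∎

### 4.2 A discrete norm on homology

We use the following theorem of Steprāns [Ste85]. It places no restriction on the cardinality of the group.

**Lemma 9 (Steprāns).** Let $G$ be an abelian group. Suppose there are a function $\|\cdot\|:G\to[0,\infty)$ and a constant $\eta>0$ such that
$$
\|g+h\|\le\|g\|+\|h\|,\qquad \|mg\|=|m|\,\|g\|
$$
for all $g,h\in G$ and $m\in\mathbb Z$, and $\|g\|\ge\eta$ for all $g\ne0$. Then $G$ is free abelian.

**Proposition 10 (Freeness).** For every open set $V\subset X$, the group $H_n(X,V)$ is free abelian.

*Proof.* We may assume $V\ne X$. By Lemma 5, a class $z\in H_n(X,V)$ has a Lipschitz representative $c$. Define
$$
\|z\|=\sup_{x\in X\setminus V}\Theta(c,x).
$$

*The definition does not depend on $c$.* If $c'$ is another Lipschitz representative, then Lemma 5 gives $c-c'=\partial a+e$, with $a,e$ Lipschitz and $|e|\subset V$. By Lemma 6 and (T1), $T_c-T_{c'}=T_e$. So $\mu_c$ and $\mu_{c'}$ agree on the open set $X\setminus|e|$, which contains $X\setminus V$. Subadditivity and homogeneity of $\|\cdot\|$ now follow from (T2).

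*The norm is finite.* The set $|\partial c|$ is a compact subset of $V$. Hence there is $r_0>0$ such that $B(x,r_0)$ misses $|\partial c|$ for every $x\notin V$. By Lemma 8,
$$
\|z\|\le L^{2n}r_0^{-n}\mu_c(X)<\infty .
$$

*The norm is discrete.* Suppose $z\ne0$. By Proposition 7, there is a point $x\in\operatorname{spt}\mu_c$ outside $V$. Let $0<r\le r_0/2$. The ball $B(x,r)$ has positive measure, so by (T4) it contains a point $x'$ with $\Theta(c,x')\ge\gamma_n$. The ball $B(x',r)$ lies in $B(x,2r)$, and so it misses $|\partial c|$. Applying Lemma 8 at $x'$ gives
$$
\mu_c(B(x,2r))\ge\mu_c(B(x',r))\ge L^{-2n}\gamma_n r^n .
$$
Letting $r\to0$, we obtain
$$
\|z\|\ge\Theta(c,x)\ge 2^{-n}L^{-2n}\gamma_n .
$$

This bound does not depend on $z$, so Lemma 9 applies. ∎

The maps $D_u$ contract $X$ to a point. Combining this with (4), Proposition 10 and the universal coefficient theorem, we find that for every non-empty open set $V$ and every abelian group $G$,
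$$
H^k(V;G)\cong H^{k+1}(X,V;G)=0\qquad\text{for all }k\ge n. \tag{6}
$$

### 4.3 Maps into spheres

**Proposition 11 (Extension).** Every continuous map $f:A\to S^n$ from a closed set $A\subset X$ extends continuously over $X$.

*Proof.* We may assume that $A$ is not empty. By Tietze's theorem and radial projection, $f$ extends to a map $g:V\to S^n$ on an open neighbourhood $V$ of $A$.

We first observe that $g\circ h$ is null-homotopic for every map $h$ from a CW complex to $V$. Let $W\to V$ be a CW approximation, so that $h$ factors through $W$ up to homotopy. The obstructions to extending a map $W\to S^n$ over the cone on $W$ lie in the groups $\widetilde H^k(W;\pi_k(S^n))$. These vanish for $k<n$ because the coefficients do, and for $k\ge n$ by (6). Since $S^n$ is a simple space, the extension exists [Hat02, Corollary 4.73]. This proves the observation.

Next we factor $f$, up to homotopy, through a simplicial complex. For each $a\in A$ choose $r(a)>0$ so that $\overline B(a,2Lr(a))$ lies in $V$ and is mapped by $g$ into an open hemisphere. Let $\{\phi_i\}$ be a locally finite partition of unity on $A$ with $\{\phi_i>0\}\subset B(a_i,r(a_i))$ for points $a_i\in A$.

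As before, put $I(x)=\{i:\phi_i(x)>0\}$, and let $P$ be the complex formed by the subsets of these finite sets. Give $P$ the weak topology; it may be infinite-dimensional. The partition of unity defines $\Phi:A\to P$, which is continuous by local finiteness. The points $a_i$ define $\mathcal B:P\to X$.

Given $x\in A$, choose $i\in I(x)$ with $r(a_i)$ largest. Every $a_j$ with $j\in I(x)$ is within $2r(a_i)$ of $a_i$. By (2), the barycentric simplex spanned by these points lies in $\overline B(a_i,2Lr(a_i))$, and so does $x$. It follows that $\mathcal B(P)\subset V$, and that $f(x)$ and $g(\mathcal B(\Phi(x)))$ are never antipodal.

Thus $f$ is homotopic to $g\circ\mathcal B\circ\Phi$, which is null-homotopic by the observation above. A constant map extends over $X$, so $f$ does too, by Borsuk's homotopy extension theorem. ∎

For a normal space, the extension property in Proposition 11 is equivalent to $\dim X\le n$ [Eng95, §3.2]. Thus $\dim X\le\operatorname{bdim}X$ when $1\le\operatorname{bdim}X<\infty$.

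This inequality is trivial if $\operatorname{bdim}X=\infty$. If $\operatorname{bdim}X=0$, then any two points lie in a connected set of zero length, so $X$ is a single point and the inequality holds again.

On the other hand, barycentric simplices are compact, and covering dimension does not increase on passing to a closed subset. Lemma 4 therefore gives
$$
\operatorname{bdim}X\le\sup_{K\text{ compact}}\dim K\le\dim X .
$$
We obtain

**Theorem 1.** If $X$ is a non-empty complete metric space with a centre of mass, then
$$
\dim X=\sup_{K\text{ compact}}\dim K=\operatorname{bdim}X .
$$

**Remark 12.** The theorem provides a substitute for a triangulation. Suppose $\operatorname{bdim}X=n<\infty$ and $\epsilon>0$. Then $X$ has a locally finite open cover by sets of diameter at most $\epsilon/L$, with no point in more than $n+1$ of them. Its nerve $P$ has dimension at most $n$. The maps $\Phi:X\to P$ and $\mathcal B:P\to X$, constructed as in Proposition 7, have a composition that moves no point by more than $\epsilon$.

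**Remark 13.** Our argument gives no bound on the Lebesgue numbers of these covers. Condition (C2) enters only through Lemma 8, and we do not know whether Theorem 1 holds without it.

## 5 Spaces with curvature bounded above

It remains to pass from small balls to the whole space, and to compare with the geometric dimension.

### 5.1 The geometric dimension

Let $X$ have curvature bounded above, and let $n$ be its geometric dimension. Kleiner proved that $n$ is the supremum of the covering dimensions of the compact subsets of $X$ [Kle99, Theorem A]. In particular, $\dim X\ge n$.

Each point of $X$ has a closed neighbourhood which, after rescaling, is a ball of radius at most $1/2$ in a complete CAT(1) space. By Lemma 2 and Theorem 1, this neighbourhood has covering dimension at most $n$. Since $X$ is paracompact, it has a locally finite cover by closed subsets of such neighbourhoods. The locally finite sum theorem [Eng95, §3.1] now gives $\dim X\le n$.

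For metric spaces we have $\operatorname{ind}X\le\operatorname{Ind}X=\dim X$, by the Katětov–Morita theorem [Eng95, §4.1]. Also, $\operatorname{ind}X\ge\operatorname{ind}K=\dim K$ for every compact $K\subset X$. So both inductive dimensions equal $n$, and we have

**Theorem 2.** If $X$ has curvature bounded above, then $\dim X$, $\operatorname{ind}X$ and $\operatorname{Ind}X$ all equal the geometric dimension of $X$.

### 5.2 Asymptotic cones and Tits boundaries

Let $X$ be a proper CAT(0) space whose isometry group acts cocompactly, and let $r$ be the largest dimension of a flat in $X$. The asymptotic cones of $X$ are complete CAT(0) spaces, and the Tits boundary is a complete CAT(1) space [BH99, II.3.10, II.9.20]. Kleiner showed that their geometric dimensions are $r$ and $r-1$ respectively [Kle99, Theorem C]. Theorem 2 then yields

**Theorem 3.** Every asymptotic cone of $X$ has covering dimension $r$, and the Tits boundary of $X$ has covering dimension $r-1$.
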